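# Stochastic approximation with subquadratic memory needs exponentially many samples

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider linear regression from a stream of noiseless observations with Gaussian regressors of unknown covariance, a basic example of stochastic optimization with state-dependent noise. In dimension $d$, least squares stores $O(d^2)$ numbers and needs $d$ samples. Stochastic approximation stores $O(d)$ numbers, but its known sample complexity is polynomial in the condition number $\kappa$, and therefore exponential in the bit length of the data.

We prove that an exponential gap is unavoidable. On problems whose data have $\mathrm{poly}(d)$ significant bits, every algorithm that stores $d^{2-\delta}$ numbers of that length needs $\exp(\Omega(d^{\delta/3}))$ samples. Polynomially many samples suffice only with the memory of least squares, up to logarithmic factors. The same bound holds for weak learning of halfspaces. We also show that the obstruction is not a fixed power of $\kappa$: for every $\beta>0$, storing $O(d)$ numbers and using $\mathrm{poly}(d,\log\kappa)\,\kappa^\beta$ samples is enough.

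## 1 Introduction

This paper studies the estimation of a vector $x^*\in\mathbb R^d$ from a stream of independent observations $(\phi_t,\eta_t)$,
$$
\eta_t=\phi_t^Tx^*,\qquad \phi_t\sim\mathcal N(0,\Sigma),\qquad \kappa^{-1}I\preceq\Sigma\preceq I, \tag{1.1}
$$
where $\Sigma$ is unknown. This is the simplest generalized linear regression (GLR) model. It amounts to minimizing $f(x)=\frac12\mathbb E(\phi^Tx-\eta)^2$. The stochastic gradient $\mathcal G(x)=\phi(\phi^Tx-\eta)$ satisfies the state-dependent noise condition
$$
\mathbb E\|\mathcal G(x)-\nabla f(x)\|^2\le\mathcal L\,[f(x)-f^*]+\sigma_*^2 \tag{SN}
$$
with $\mathcal L=2(d+1)$ and $\sigma_*=0$.

Ilandarideva, Juditsky, Lan and Li [8] gave a stochastic approximation (SA) method that matches the oracle lower bounds of [20] under (SN). It solves (1.1) to constant accuracy with $O(d\kappa)$ samples. The accelerated method of Jain et al. [9], which is tailored to least squares, needs $\widetilde O(d\sqrt\kappa)$ samples. Kelner et al. [10] obtained polylogarithmic dependence on $\kappa$ when the spectrum has a few clusters, at a cost exponential in their number.

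Oracle lower bounds do not explain these rates, because $d$ observations already determine $x^*$. What SA saves is memory. This raises the question of whether *any* method with much less memory than least squares can have comparable sample complexity [17, 19].

Over $\mathbb F_2$ the answer is no. Raz [15] proved that learning parities requires quadratic memory or exponentially many samples, confirming a conjecture of Steinhardt, Valiant and Wager [18]. Real linear regression was one motivation for that conjecture (see [17]), but the known bounds for it are far smaller. For $\Sigma=I$ and accuracy $\epsilon$, Sharan, Sidford and Valiant [17] showed that $d^2/4$ bits of memory force $\Omega(d\log\log(1/\epsilon))$ samples. This was recently improved to $\Omega(d\log(1/\epsilon))$ [14]. Both bounds are polynomial in the dimension and the bit length.

Dagan, Kur and Shamir [3] proved quadratic memory bounds for streams of limited length. Memory–query tradeoffs are also known for nonsmooth minimization and for feasibility problems [1, 12, 13], including exponential ones at high accuracy [21]. They concern oracles that answer the queries of the algorithm. To the best of our knowledge, no superpolynomial memory–sample tradeoff was known for real linear regression.

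### 1.1 Contributions and organization

Call $\lceil\log_2\kappa\rceil$ bits a *word*. For $\kappa\ge d$, least squares solves (1.1) with $O(d^2)$ words. Our results are as follows.

1. If $\log\kappa$ is at least a fixed polynomial in $d$, every algorithm with $M$ words of memory needs
$$
N\ge\exp\big(\Omega\big((d^2/M)^{1/3}\big)\big)
$$
samples to reach constant accuracy. No restriction is placed on the form or the running time of its updates.

2. The same bound holds for predicting the labels of a halfspace slightly better than by chance, even for a mixture of two Gaussians.

3. With $O(md)$ words, $(d\log\kappa)^{O(m)}\kappa^{2/m}$ samples suffice. Thus with linear memory the dependence on $\kappa$ can be made smaller than any fixed power, although it cannot be made polylogarithmic.

Section 2 defines the model, and Section 3 states the lower bounds. Section 4 describes the hard instance and the steps of its analysis. Section 5 gives the algorithm. All proofs are in the appendix.

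### 1.2 Notation

We put $n=d+1$. The letters $c,C,C_0$ denote positive absolute constants. We write $\|\cdot\|$ for the Euclidean and spectral norms, and $\langle A,B\rangle=\operatorname{tr}A^TB$. For matrices indexed by memory states we use the submultiplicative norm
$$
\|F\|_\diamond=\max_u\sum_v|F_{uv}|.
$$
The Fourier transform of a signed measure is $\widehat\lambda(\Xi)=\int e^{i\langle\Xi,X\rangle}\lambda(dX)$.

For a symmetric matrix variable $W$, let $\partial$ be the symmetric matrix of operators $\partial_{ab}=\frac{1+\delta_{ab}}2\,\partial/\partial W_{ab}$. A *minor of order $a$* is the differential operator given by the determinant of an $a\times a$ submatrix of $\partial$.

## 2 Problem statement

### 2.1 Assumptions

The observations $z_t=(\phi_t,\eta_t)\in\mathbb R^n$ follow (1.1), and $\|x^*\|\le1$. An algorithm *solves* the problem if, for every such pair $(\Sigma,x^*)$, its output satisfies
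$$
\mathbb P\{\|\widehat x-x^*\|<1/2\}\ge2/3 .
$$

### 2.2 Streaming setup

An algorithm with $S$ bits of memory and $N$ samples has $2^S$ states and a fixed initial state. At step $t$ it reads $z_t$ exactly and changes state according to a stochastic matrix $\psi_t(z_t)$, where $\psi_t$ is an arbitrary Borel map. The output is a possibly randomized function of the final state.

The maps $\psi_t$ may depend on $d$, on $\kappa$, and on a random string that is independent of the data and not counted as memory. In the lower bounds we condition on this string. Memory of $M$ words means $S=M\lceil\log_2\kappa\rceil$.

## 3 Exponential lower bound for linear regression

**Theorem 1.** *Let $d\ge C$, $\log_2\kappa\ge d^C$ and $M\ge1$. Every algorithm that solves (1.1) with $M$ words of memory uses*
$$
N\ \ge\ \tfrac14\,2^{\,c\,(d^2/M)^{1/3}} \tag{3.1}
$$
*samples.*

**Remarks.** Take $\log_2\kappa=\lceil d^C\rceil$. Least squares then solves the problem in polynomial time from $d$ samples. In contrast, $d^{2-\delta}$ words force $\exp(\Omega(d^{\delta/3}))$ samples, and polynomially many samples force $\Omega(d^2/\log^3d)$ words.

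The statement is in words because samples rounded to much less than a word per coordinate no longer determine $x^*$. In bits, (3.1) gives the superquadratic bound $S=\Omega(d^2\log\kappa/\log^3N)$.

A GLR response $u(\phi^Tx^*)+\zeta$, with known activation and known noise law, can be simulated from (1.1). Hence Theorem 1 applies to all such models.

**Corollary 1.** *Let $d,\kappa,M$ be as in Theorem 1. Consider distributions of pairs $(v,y)\in\mathbb R^n\times\{\pm1\}$ such that $\mathbb E\|v\|^2\le2n$ and, for some unit vector $w$, $y\langle w,v\rangle\ge1/\kappa$ almost surely. Suppose that, for every such distribution, a learner with $M$ words reads $N$ pairs and then predicts a fresh label, from its state and the fresh point, correctly with probability at least $0.51$. Then (3.1) holds.*

## 4 Analysis for a multi-scale Gaussian design

### 4.1 The design

From now on observations are row vectors. Fix integers $m\ge2$ and $k\ge1000$ with $mk\le n-2$, and a number $\ell\ge n^{C_0}$. Put
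$$
\varepsilon=e^{-\ell},\qquad r=\lfloor k/20\rfloor,\qquad R=2r,\qquad n_j=n-jk .
$$
Throughout this section we assume
$$
S\le kr\ell/100,\qquad N\le2^{m-1}. \tag{4.1}
$$

The *keys* $K_j\in\mathbb R^{k\times n_j}$, $1\le j\le m$, are independent and uniform on $\{\|K\|\le1/(10n)\}$. They are drawn once for the whole stream. Starting from $z^{(j)}\sim\mathcal N(0,\Theta)$ in $\mathbb R^{n_j}$, define
$$
z^{(i-1)}=\big(g_i,\ g_iK_i+\varepsilon z^{(i)}\big),\qquad i=j,\dots,1, \tag{4.2}
$$
where the $g_i\sim\mathcal N(0,I_k)$ are independent. Let $\mathcal P^j_\Theta$ be the law of $z^{(0)}$ given the keys. It is a centered Gaussian law in which $z^{(j)}$ is hidden under $j$ masks.

A matrix $B\in\mathbb R^{D\times n_j}$ is *admissible at level $j$* if $D\le n_j$ and $\|B\|\le10$.

**Theorem 2.** *Let $B,B'$ be admissible at level $m$. Run an algorithm satisfying (4.1) on samples from $\mathcal P^m_{B^TB}$, and on samples from $\mathcal P^m_{B'^TB'}$. The two laws of its final state, averaged over the keys, are within $\varepsilon^{1/4}$ in total variation.*

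We write $\Lambda$ for any quantity bounded by $\ell^{n^C}$. The constant $C$ may change from line to line but does not depend on $C_0$. Since $N\le2^n$ and $S\le n^2\ell$, this covers $N$, $S$, $n!$ and all volumetric constants, as well as products of $n$ such quantities. We choose $C_0$ last, so that every $\Lambda$ below is at most $\varepsilon^{-1/4}$.

### 4.2 Transition matrices of time windows

It is convenient to add a tiny noise. Let $\tau=16^{-S}\varepsilon^2$. For a *window* $\mathcal I$, meaning an interval of $\{1,\dots,N\}$, define the time-ordered product
$$
F^j_{\mathcal I}(\Theta)=\prod_{t\in\mathcal I}\mathbb E\,\psi_t\big(z+\tau(0,h)\big),\qquad z\sim\mathcal P^j_\Theta,\quad h\sim\mathcal N(0,I_{n_1}).
$$
This stochastic matrix depends on $K_1,\dots,K_j$. In the statements below, $\mathbb E$ is the expectation over the keys.

**Lemma 1.** *For fixed $\Theta$, replacing $\tau$ by $0$ changes $F^m_{\{1,\dots,N\}}(\Theta)$ by at most $\Lambda\varepsilon$ in $\mathbb E\|\cdot\|_\diamond$.*

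For admissible $B$ put $f^j_{\mathcal I,B}(W)=F^j_{\mathcal I}(B^TWB)$. The next lemma allows us to exchange derivatives of this function for signed averages.

**Lemma 2.** *Fix the keys and $j\ge1$, and let $f=f^j_{\mathcal I,B}$.*

*(a) The function $f$ is smooth on the closed cone $\{W\succeq0\}$, with bounded derivatives. Those of order at most $n$ are bounded by $e^\Lambda$.*

*(b) At $W=I$, the derivatives of order at most $n$ are bounded by $\Lambda$.*

*(c) There is a function $s$ on $\mathbb R$, depending only on $n,N,\ell$, supported in $[-n^{-2},n^{-2}]$ and with $\|s\|_{C^n}\le\Lambda$, that has the following property. Let $h$ be either $f(W)$, in the variables $(W_{ab})_{a\le b}$, or $f(T^TT)$, in the entries of $T\in\mathbb R^{D\times D}$. Let $\mathbf s$ be the product of copies of $s$ over these variables, centered at $I$. For every partial derivative $\mathcal D$ of order between $0$ and $n$, with formal adjoint $\mathcal D^*$,*
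$$
\Big\|\mathcal Dh(I)-\int(\mathcal D^*\mathbf s)\,h\Big\|_\diamond\le\Lambda\varepsilon .
$$

Minors measure how many samples a transition matrix effectively uses: the expectation of a function of fewer than $r$ Gaussian samples is annihilated by all minors of order $r$. The following lemma is a stable converse.

**Lemma 3.** *Let $j\ge1$ and $\delta\ge\varepsilon$. Suppose that*
$$
\mathbb E\|\det(\partial)f^j_{\mathcal I,B}(I)\|_\diamond\le\delta
$$
*for all admissible $B$ with more than $R$ rows. For each $D$ with $R\le D\le n_j$, there is a nonrandom signed measure $\nu$ on $\mathbb R^{R\times D}$, of total variation at most $\Lambda$, such that*
$$
\mathbb E\Big\|F^j_{\mathcal I}(B^TB)-\int F^j_{\mathcal I}(B^TT^TTB)\,\nu(dT)\Big\|_\diamond\le\Lambda\delta
$$
*for all $B\in\mathbb R^{D\times n_j}$ with $\|B\|\le5$.*

The limited memory is exploited in the next lemma. It says that a transition using $R=2r$ masked samples effectively uses fewer than $r$ of the samples under the mask.

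**Lemma 4.** *Let $\psi(G,Y)$, with $G\in\mathbb R^{R\times k}$ and $Y\in\mathbb R^{R\times r}$, be a Borel function taking values in the $2^S\times2^S$ matrices. Assume $\|\psi\|_\diamond\le1$, and $\psi=0$ when $\|G\|>2$. Let $\lambda$ be a signed measure on $\{X\in\mathbb R^{R\times r}:\|X\|\le20\varepsilon\}$, of total variation at most $1$, with $\widehat\lambda(\Xi)=0$ whenever $\operatorname{rank}\Xi<r$. Then*
$$
\int_{K\in\mathbb R^{k\times r},\,\|K\|\le1}\Big\|\iint\psi(G,GK+X)\,dG\,\lambda(dX)\Big\|_\diamond dK\le\Lambda\varepsilon^{1/2}.
$$

**Proposition 1.** *Let $1\le j\le m$ and $|\mathcal I|\le2^{j-1}$. For every $B$ admissible at level $j$ and every minor $\mathcal D$ of order at least $r$,*
$$
\mathbb E\|\mathcal Df^j_{\mathcal I,B}(I)\|_\diamond\le\Lambda\varepsilon^{1/2}.
$$

**Remarks.** Doubling a window doubles its effective number of samples, and one more mask halves that number again. The weight $\Lambda$ in Lemma 3 is not inherited from the previous level. This is why the errors grow like $\Lambda^m$ rather than $\Lambda^{2^m}$.

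Several ingredients have precedents. Nested levels and time periods are used by Blanchard [1]. Lemma 3 rests on Gårding's fundamental solution of $\det(\partial)$ [4, 5]. The proof of Lemma 4 adapts the decomposition of rectangles into dense pieces from [6, 7] to real matrices at all scales. It combines this with a form of the double large sieve [2].

## 5 Recursive preconditioning with linear memory

Let $\kappa\ge d\ge2$, and let $m$ be an integer with $1\le m\le\log\kappa/\log d$. Let $\gamma$, $h$ and $1/q$ be the largest powers of two not exceeding $\kappa^{-1/m}/12$, $\gamma/d$ and $1/(100md^2)$, respectively.

The following method never stores its preconditioner. It recomputes each entry, when needed, from fresh samples.

**Algorithm 1** (recursive preconditioning).

1. Draw and store $u_0,\dots,u_{m-1}$, independent and uniform on $\{0,1/q,\dots,1-1/q\}$.
2. Define, without computing them, $P_0=I$ and, for $0\le j<m$,
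$$
\Sigma_j=P_j^T\Sigma P_j,\qquad \widetilde\Sigma_j=h\lfloor\Sigma_j/h+u_j\rfloor+2\gamma I,\qquad P_{j+1}=P_jV_j .
$$
The shift and the floor act entrywise. The matrix $V_j$ is $0.9$ times the inverse of the upper Cholesky factor of $\widetilde\Sigma_j$, rounded to a fixed dyadic grid of mesh between $1/(40d)$ and $1/(20d)$.
3. Starting from $x=0$, repeat $O(\log\kappa)$ times the update $x\leftarrow x-P_mP_m^T\widehat g$, where $\widehat g$ is a fresh mini-batch gradient.

**Theorem 3.** *Algorithm 1 can be implemented so that it solves (1.1) with $O(md)$ words and at most $(d\log\kappa)^{Cm}\kappa^{2/m}$ samples.*

**Remarks.** It is conjectured in [17] that, for polynomially bounded $\kappa$, subquadratic memory forces $d\cdot\mathrm{poly}(\kappa)$ samples. For $\kappa=d^a$ with $a\ge2$ fixed and $d$ large, Theorem 3 with $m=\lceil\sqrt a\,\rceil$ uses $O_a(d\log d)$ bits and $\kappa^{O(1/\sqrt a)}$ samples. So the conjecture cannot hold for (1.1) with an exponent independent of $a$.

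Making recomputation consistent by randomly shifted rounding is an idea of Saks and Zhou [16]. Faster linear-space solvers than the elementary one used here are given in [11].

## 6 Concluding remarks

For Gaussian linear regression, no algorithm combines substantially subquadratic memory with a number of samples that is polynomial in the dimension and the bit length. Two questions remain. Our lower bound needs $\log\kappa\ge d^C$, so it says nothing about polynomially bounded $\kappa$. We also do not know whether the exponent $1/3$ in (3.1) can be improved.

## A Appendix: proofs

### A.1 Proof of Lemmas 1 and 2

**Proof of Lemma 1.** Stochastic matrices have norm one. It therefore suffices to switch on the noise for one step and one coordinate at a time, and there are at most $Nn\le\Lambda$ such switches.

Let $u\in\mathbb R^k$ be the column of $K_1$ belonging to the chosen coordinate, and fix all other key entries. The change in any entry of the one-step transition matrix has the form
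$$
\Delta(u)=\mathbb E\,q(g,gu),\qquad q(g,y)=\mathbb E_\zeta\,p(g,y+\tau\zeta)-p(g,y).
$$
Here $g$ and $\zeta$ are standard Gaussian, and $p$ takes values in $[0,1]$ and does not depend on $u$.

Let $u$ be standard Gaussian for the moment, and let $g'$ be an independent copy of $g$. Then $\mathbb E\Delta(u)^2=\mathbb E\,q(g,gu)q(g',g'u)$. Given $g$, $g'$ and $g'u$, the variable $gu$ is Gaussian with standard deviation $\rho=\operatorname{dist}(g,\mathbb Rg')$. A shift by $\tau\zeta$ changes its law by at most $\tau|\zeta|/\rho$ in total variation. Since $\rho\sim\chi_{k-1}$,
$$
\mathbb E\Delta(u)^2\le\tau\,\mathbb E\rho^{-1}\le\tau .
$$
Hence $\int_{\|u\|\le1}|\Delta(u)|\,du\le\Lambda\sqrt\tau$. The density of $K_1$ is at most $\Lambda$. Summing over the $4^S$ entries gives the bound $\Lambda4^S\sqrt\tau=\Lambda\varepsilon$. ∎

**Proof of Lemma 2.** Each observation is $\varepsilon^j(0,y_tB)$, with $y_t\sim\mathcal N(0,W)$, plus an independent Gaussian vector whose law does not depend on $W$.

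(a) A derivative in $W$ acts as a sum of second derivatives in the last $n_1$ coordinates of the observations. These can be moved onto the density of the added noise. Derivatives of order at most $n$ are thus bounded by $(CnN/\tau)^{Cn}\le e^\Lambda$.

(b) We can write $f(W)=\int\Phi(y)\prod_t\gamma_W(y_t)\,dy$, where $\|\Phi\|_\diamond\le1$ and $\gamma_W$ is the Gaussian density. For complex symmetric $W$ with $\|W-I\|\le\theta\le1/4$,
$$
\int|\gamma_W|=|\det W|^{-1/2}\det(\operatorname{Re}W^{-1})^{-1/2}\le e^{3n\theta}.
$$
Put $\varrho=1/(100n^2N)$. Both choices of $h$ in (c) are then holomorphic and bounded by $e$ on the polydisc of radius $4\varrho$ about $I$. By Cauchy's estimates, $\|\mathcal Dh\|_\diamond\le\Lambda$ on the polydisc of radius $3\varrho$.

(c) Let $p=\lceil\ell\rceil$. By the last estimate, on the polydisc of radius $\varrho$ the function $\mathcal Dh$ is within $\Lambda3^{-p}\le\Lambda\varepsilon$ of its Taylor polynomial of degree $p$.

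Let $v(y)=(1-y^2)_+^{n+1}$. By Nikolskii's inequality on $[-\frac12,\frac12]$, evaluation at $0$ has norm at most $\Lambda$ on the polynomials of degree at most $p$ in $L^2(v)$. Let $q$ represent this functional, and put $s_0=qv$. Integration against $s_0$ evaluates these polynomials at $0$. The inequalities of Nikolskii and Markov give $\|s_0\|_{C^n}\le\Lambda$.

Take $s(y)=s_0(y/\varrho)/\varrho$. Then $\int\mathbf s\,\mathcal Dh$ is within $\Lambda\varepsilon$ of $\mathcal Dh(I)$. Integration by parts completes the proof. ∎

### A.2 Proof of Lemma 3

Let $B$ be admissible with $D>R$ rows, and write $f=f^j_{\mathcal I,B}$. For $Z\in\mathbb R^{D\times2}$ put $W_Z=I-ZZ^T$.

**1°. An integral identity.** Let $z_1,z_2$ be the columns of $Z$. The substitution $z_2=(I-z_1z_1^T)^{1/2}y$ gives, for $0<a\le1$,
$$
\int_{\|Z\|<1}(\det W_Z)^{a-1}dZ=\int_{\|z\|<1}(1-\|z\|^2)^{a-\frac12}dz\int_{\|y\|<1}(1-\|y\|^2)^{a-1}dy\le\frac\Lambda a. \tag{A.1}
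$$
For $W\succeq0$ define
$$
\mathcal C_af(W)=\det(\partial_V)\Big[(\det V)^af(W^{1/2}VW^{1/2})\Big]_{V=I}.
$$
This is a polynomial in $a$ whose coefficients are continuous in $W$. For $W\succ0$, a linear change of variables gives
$$
\det(\partial)\big[(\det W)^af\big]=(\det W)^{a-1}\mathcal C_af(W).
$$
We claim that for all $a>0$,
$$
f(I)=\pi^{-D}\int_{\|Z\|<1}(\det W_Z)^{a-1}\,\mathcal C_af(W_Z)\,dZ. \tag{A.2}
$$

For $a>D$, the function $\phi=(\det W)^af(W)\mathbf 1\{W\succ0\}$ is $C^D$ and has polynomial growth, as do its derivatives. Consider its Laplace transform at $\xi\succ0$. Applying $\det(\partial)$ multiplies the transform by $\det\xi$, while
$$
\int e^{-\langle\xi,ZZ^T\rangle}dZ=\pi^D/\det\xi .
$$
By uniqueness of the Laplace transform,
$$
\phi(W)=\pi^{-D}\int(\det(\partial)\phi)(W-ZZ^T)\,dZ .
$$
At $W=I$ this is (A.2). By (A.1), the right side of (A.2) is analytic for $\operatorname{Re}a>0$, which proves the claim.

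**2°. The limit $a\downarrow0$.** Write $\mathcal C_a=\mathcal C_0+a\mathcal C'+O(a^2)$. By (A.1), the measures $\pi^{-D}a(\det W_Z)^{a-1}dZ$ converge weakly along a subsequence. The limit $\mu$ has mass at most $\Lambda$, is supported on $\{\det W_Z=0\}$, and does not depend on $f$. Therefore
$$
f(I)=\int\mathcal C'f(W_Z)\,\mu(dZ)+\pi^{-D}\int_{\|Z\|<1}(\det(\partial)f)(W_Z)\,dZ. \tag{A.3}
$$

Apply the hypothesis to the admissible matrix $W_Z^{1/2}B$, and use Lemma 2(a). With $1/a=\max\{1,\ln(e^\Lambda/\delta)\}$ we obtain
$$
\mathbb E\|(\det(\partial)f)(W_Z)\|_\diamond\le\min\{\delta/\det W_Z,\ e^\Lambda\}\le e\,\delta\,(\det W_Z)^{a-1}.
$$
Since $\delta\ge\varepsilon$, we have $1/a\le\Lambda$. By (A.1), the last term of (A.3) has expected norm at most $\Lambda\delta$.

**3°. Reduction of the rank.** The quantity $\mathcal C'f(W)$ is a combination of derivatives of $V\mapsto f(W^{1/2}VW^{1/2})$ at $I$. These have order at most $D$, and the absolute values of the coefficients sum to at most $\Lambda$. By Lemma 2(c), it is within $\Lambda\varepsilon$ of a signed average of this function over $\|V-I\|\le1/n$, with total variation at most $\Lambda$.

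If $W\preceq I$ is singular, then $W^{1/2}VW^{1/2}=T^TT$ for a measurable choice of $T\in\mathbb R^{(D-1)\times D}$ with $\|T\|\le1+\frac1{2n}$. So (A.3) gives the required representation with $D-1$ rows in place of $R$, for every admissible $B$.

Iterate this $D-R\le n$ times. Starting from $\|B\|\le5$, all matrices that occur have norm at most $5(1+\frac1{2n})^n\le10$. ∎

### A.3 Two auxiliary lemmas

Let $p,q\le n$, and let $A\in\mathbb R^{p\times p}$ satisfy $\|A^{-1}\|\le1$. An *$A$-cell* in $\mathbb R^{p\times q}$ is a set $\{Z:\|A(Z-Z^0)\|\le1\}$. We use three volumetric facts:

- An $A$-cell has volume at most $\Lambda|\det A|^{-q}$.
- Its dilation by a factor $n^C$ is covered by $\Lambda$ $A$-cells.
- The unit ball is covered by $\Lambda|\det A|^q$ $A$-cells.

A positive measure on $\{a\in\mathbb R^{p\times k}:\|a\|\le4\}$ is *spread* if, for every such $A$, each $A$-cell has mass at most $\Lambda|\det A|^{-0.9k}$. For example, Lebesgue measure on $\{\|a\|\le2\}$ is spread.

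**Lemma 5.** *Let $q\ge k$, and let $\mu$ be a measure on $\{Z\in\mathbb R^{p\times q}:\|Z\|\le5\}$ with density at most $1$. This set splits into a remainder of mass at most $\theta=2^{-S}\varepsilon$ and finitely many pieces. Each piece lies in some $A$-cell, with center $Z^0$, such that:*

*(i) fewer than $r/2$ singular values of $A$ exceed $\varepsilon^{-1/4}$;*

*(ii) if $Z$ follows the normalized restriction of $\mu$ to the piece, the first $k$ columns of $A(Z-Z^0)$ have a spread law.*

*Proof.* Suppose the remaining measure $\mu'$ has mass greater than $\theta$. Give each $A$-cell $E$ the score $\mu'(E)|\det A|^{q-k/10}$. The score is at most $\Lambda|\det A|^{-k/10}$, and some $I$-cell has score at least $\theta/\Lambda$. Choose a cell whose score is at least half the supremum, and remove what remains of it as the next piece.

For this cell, $|\det A|^{k/10}\le\Lambda/\theta\le e^{S+2\ell}$. The masses of the pieces are therefore bounded below, so the procedure terminates. All singular values of $A$ are at least $1$. By (4.1), the number that exceed $\varepsilon^{-1/4}$ is at most
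$$
\frac{40(S+2\ell)}{k\ell}\le0.4r+\frac{80}k<\frac r2 .
$$

For (ii), compare the chosen score with the scores of $A'A$-cells. This shows that $A(Z-Z^0)$ falls in any $A'$-cell with probability at most $2|\det A'|^{-q+k/10}$. Covering the last $q-k$ columns by $\Lambda|\det A'|^{q-k}$ cells proves the claim. ∎

Now let $b\in\mathbb R^{k\times r}$ be random, with $\|b\|\le1$, and suppose the law of $b^T$ is spread. Put $\varphi(U)=\mathbb Ee^{i\langle U,b\rangle}$. For $a\in\mathbb R^{p\times k}$ define
$$
H(a)=\int_{\mathbb R^{p\times r}}(1+\|\Xi\|)^2\,|\varphi(a^T\Xi)|\,d\Xi .
$$
When $H(a)<\infty$, Fourier inversion shows that $ab$ has a density. This density and its first two derivatives are bounded by $\Lambda H(a)$.

**Lemma 6.** *If $p\in\{R,2R\}$ and $\mu$ is a spread measure on $\mathbb R^{p\times k}$, then $\int H^2d\mu\le\Lambda$.*

*Proof.* Fix $\Xi$ with singular values $\sigma_1,\dots,\sigma_r$. Put $\bar\sigma_i=\max\{1,\sigma_i\}$ and $\Pi=\prod_i\bar\sigma_i$. We first show that
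$$
\int|\varphi(a^T\Xi)|^2\mu(da)\le\Lambda\Pi^{-0.8k}. \tag{A.4}
$$
Spreadness is invariant under orthogonal transformations of the rows, so we may assume $\Xi$ is diagonal. Let $\mu'$ be the image of $\mu$ under $a\mapsto U=a^T\Xi$. It is supported on the box $|U_{li}|\le4\bar\sigma_i$. It gives every unit cube mass at most $\Lambda\Pi^{-0.9k}$.

Let $v$ be independent of $b$ and uniform on the box $|v_{li}|\le1/(4\bar\sigma_i)$. Its characteristic function $\chi$ is at least $1/\Lambda$ on the support of $\mu'$. Since $b^T$ has a spread law, the density of $b+v$ is at most $\Lambda\Pi^{k-0.9k}$. Plancherel's identity then gives $\|\chi\varphi\|_2^2\le\Lambda\Pi^{0.1k}$.

All entries of $b+v$ lie in $[-2,2]$. Hence $\chi\varphi=(\chi\varphi)*\zeta$, where $\zeta$ is a tensor power of a fixed Schwartz function. By Cauchy–Schwarz, $|\chi\varphi|^2\le\Lambda\,|\chi\varphi|^2*|\zeta|$. Integrating against $\mu'$ gives (A.4).

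By Minkowski's inequality, with $t=0.4k-2\ge p+r$,
$$
\|H\|_{L^2(\mu)}\le\Lambda\int\Pi^{-t}d\Xi\le\Lambda\int\det(I+\Xi\Xi^T)^{-t/2}d\Xi .
$$
Integrate one column at a time, using $\det(Q+\xi\xi^T)=(1+\xi^TQ^{-1}\xi)\det Q$. The last integral equals
$$
\prod_{i=0}^{r-1}\int_{\mathbb R^p}(1+\|y\|^2)^{-(t-i)/2}dy\le\Lambda .\qquad∎
$$

### A.4 Proof of Lemma 4

**1°. Conditioning on the starting state.** Partition the ball of keys into $2^S$ sets according to which row attains the norm $\|\cdot\|_\diamond$. Apply Lemma 5 to Lebesgue measure on each set, in the variable $K^T$. The remainders have total volume at most $\varepsilon$, so they contribute at most $\Lambda\varepsilon$. It suffices to bound the average of the integrand over each piece by $\Lambda\varepsilon^{1/2}$.

On a piece we have $K=K^0+b\Gamma^{-1}$, where $\|b\|\le1$ and $b^T$ has a spread law. There is also an orthogonal projector $P'$, of rank less than $r/2$, with $\|(I-P')\Gamma\|\le\varepsilon^{-1/4}$. Put $X_1=XP'$ and $X'=X(I-P')\Gamma$. Then
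$$
GK+X=GK^0+X_1+(Gb+X')\Gamma^{-1}. \tag{A.5}
$$

Disintegrate $\lambda$ as $\lambda_{X_1}(dX')\,\pi(dX_1)$, where $\pi$ is the image of $|\lambda|$. Each $\lambda_{X_1}$ has total variation at most $1$. If $\operatorname{rank}\Xi'\le r/2$, the Fourier transform of the measure $\widehat\lambda_{X_1}(\Xi')\pi(dX_1)$ at $\Xi_1$ is
$$
\widehat\lambda\big(\Xi_1P'+\Xi'\Gamma^T(I-P')\big)=0 .
$$
Taking a countable dense set of $\Xi'$, we see that for almost every $X_1$ the function $\widehat\lambda_{X_1}$ vanishes on all matrices of rank at most $r/2$.

Fix such an $X_1$ and write $\lambda'=\lambda_{X_1}$. This measure is supported on $\|X\|\le20\varepsilon^{3/4}$. By (A.5), it remains to prove
$$
\sum_v\mathbb E_b\Big|\iint\psi_v(G,Gb+X)\,dG\,\lambda'(dX)\Big|\le\Lambda\varepsilon^{1/2} \tag{A.6}
$$
for $2^S$ scalar functions with $\sum_v|\psi_v|\le1$. We may assume that they vanish unless $\|G\|\le2$ and $\|Y\|\le3$.

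**2°. Conditioning on the final state.** Apply Lemma 5 to each measure $|\psi_v(Z)|\,dZ$, where $Z=(G,Y)$. Let $e(Z)$ be the sum of the densities of the remainders. Then $0\le e\le1$ and $\int e\le\varepsilon$. By Cauchy–Schwarz and Lemma 6, the remainders contribute to (A.6) at most
$$
\Lambda\int e(Z)H(G)\,dZ\le\Lambda\varepsilon^{1/2}.
$$

Index the pieces, for all $v$ together, by $\rho$. For a piece, let $\alpha_\rho$ be the restriction of $\psi_v$ to it, let $w_\rho=\int|\alpha_\rho|$, and let $A$ be its matrix. Put
$$
L_\rho(b,X)=\int\alpha_\rho(G,Gb+X)\,dG .
$$
By Lemma 5(i), there is an orthogonal projector $P$, of rank less than $r/2$, with $\|A(I-P)\|\le\varepsilon^{-1/4}$. The image of $\lambda'$ under $X\mapsto PX$ has zero Fourier transform. Therefore $\int L_\rho(b,PX)\lambda'(dX)=0$.

It now suffices to show, for each fixed $X$ with $\|X\|\le20\varepsilon^{3/4}$, that
$$
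\sum_\rho\mathbb E_b|E_\rho|\le\Lambda\varepsilon^{1/2},\qquad E_\rho=L_\rho(b,X)-L_\rho(b,PX). \tag{A.7}
$$
Put $\Delta=X-PX$. Note that $\|\Delta\|\le\|A\Delta\|\le20\varepsilon^{1/2}\le1$.

**3°. Support and second moment.** Let $\mathbb E_\rho$ denote expectation over independent $Z=(G,Y)$ and $Z'=(G',Y')$, each with density $|\alpha_\rho|/w_\rho$.

If $E_\rho\ne0$, the cell contains a point of the form $(G_0,G_0b+X)$ or $(G_0,G_0b+X-\Delta)$. Every point $(G,Y)$ of the cell then satisfies $\|A(Y-Gb-X)\|\le5$. Bounding the density of $Gb$ gives
$$
\mathbb P_b\{E_\rho\ne0\}\le\Lambda|\det A|^{-r}\,\mathbb E_\rho H(G). \tag{A.8}
$$

Next put
$$
\widetilde G=\begin{pmatrix}G\\A(G'-G)\end{pmatrix}\in\mathbb R^{2R\times k},
$$
and let $p_{\widetilde G}$ be the density of $\widetilde Gb$. It exists almost everywhere by step 4°. The density of $(Gb,G'b)$ at $(y,y')$ is $|\det A|^rp_{\widetilde G}(y,A(y'-y))$. Hence, for any $X',X''$,
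$$
\mathbb E_b\,L_\rho(b,X')L_\rho(b,X'')=|\det A|^r\iint\alpha_\rho(Z)\alpha_\rho(Z')\,p_{\widetilde G}\big(Y-X',\,A(Y'-X''-Y+X')\big)\,dZ\,dZ' .
$$
Expanding $E_\rho^2$ produces a mixed second difference of $p_{\widetilde G}$, with increments $(\Delta,-A\Delta)$ and $(0,A\Delta)$. Thus
$$
\mathbb E_bE_\rho^2\le\Lambda\varepsilon\,w_\rho^2\,|\det A|^r\,\mathbb E_\rho H(\widetilde G). \tag{A.9}
$$
The determinants in (A.8) and (A.9) cancel. Two applications of Cauchy–Schwarz give
$$
\sum_\rho\mathbb E_b|E_\rho|\le\Lambda\varepsilon^{1/2}\Big(\sum_\rho w_\rho\mathbb E_\rho H(G)\Big)^{1/2}\Big(\sum_\rho w_\rho\mathbb E_\rho H(\widetilde G)\Big)^{1/2}. \tag{A.10}
$$

**4°. Both mixtures are spread.** Since $\sum_\rho|\alpha_\rho|\le1$, the measure $\sum_\rho w_\rho\operatorname{Law}_\rho(G)$ has density at most $\Lambda$. It is therefore spread.

For $\widetilde G$, first note that $\|\widetilde G\|\le4$. Consider an $A'$-cell in $\mathbb R^{2R\times k}$. Multiplying $A'$ on the left by an orthogonal matrix, we may assume it is block lower triangular. Its diagonal blocks $A_1,A_2$ satisfy $\|A_i^{-1}\|\le1$.

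If $\widetilde G$ lies in the cell, then $G$ lies in a fixed $A_1$-cell. In addition, $A(G'-G)$ lies in an $A_2$-cell determined by $G$. The first event has total mass at most $\Lambda|\det A_1|^{-0.9k}$. Given $\rho$ and $Z$, the second has probability at most $\Lambda|\det A_2|^{-0.9k}$, by Lemma 5(ii). Hence $\sum_\rho w_\rho\operatorname{Law}_\rho(\widetilde G)$ is spread.

By Lemma 6, both sums in (A.10) are at most $\Lambda$. This proves (A.7). ∎

### A.5 Proof of Proposition 1 and Theorem 2

**Proof of Proposition 1.** We prove by induction a bound $\delta_j$ at level $j$, with $\delta_1=\varepsilon^{1/2}$ and $\delta_{j+1}=\Lambda\delta_j$. The factor $\Lambda$ is the same at every level. Since $m\le n$, this suffices.

For a window of one sample, all minors of order at least two vanish. Indeed, the Gaussian density satisfies $\partial_{ab}\gamma_W=\frac12\,\partial^2\gamma_W/\partial y_a\partial y_b$, and this matrix of commuting operators has rank one. This settles $j=1$.

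Assume the bound at level $j<m$, and let $|\mathcal I|\le2^j$.

**1°. Doubling the window.** Split $\mathcal I$ into two windows of length at most $2^{j-1}$. Then $f^j_{\mathcal I,B}=f_1f_2$. The Leibniz rule and Laplace expansion write $\det(\partial)(f_1f_2)$ as a sum of at most $4^n$ terms $\pm(\mathcal D_1f_1)(\mathcal D_2f_2)$, where $\mathcal D_1,\mathcal D_2$ are complementary minors.

If $B$ has more than $R=2r$ rows, one of these minors has order at least $r$. Bound that factor by the induction hypothesis and the other by Lemma 2(b). This shows that Lemma 3 applies to $\mathcal I$ with $\delta=\Lambda\delta_j$.

**2°. Passing to the next level.** Let $B$ be admissible at level $j+1$. Put $K=K_{j+1}$ and
$$
B_K=\begin{pmatrix}I_k&K\\0&\varepsilon B\end{pmatrix},\qquad \Psi(Y)=F^j_{\mathcal I}(Y^TY),\qquad h(T)=\Psi(TB_K).
$$
Then $\|B_K\|\le2$, and $\Psi$ does not depend on $K$. By (4.2),
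$$
h(I_k\oplus T')=f^{j+1}_{\mathcal I,B}(T'^TT').
$$

On functions of $T^TT$, the operator $\partial/\partial T_{ab}$ acts as $2\sum_cT_{ac}\partial_{cb}$. In each term of a minor, every row index $a$ occurs once, so the coefficients $T_{ac}$ are never differentiated. Consequently, a minor of order $a$ of $f^{j+1}_{\mathcal I,B}$ at $I$ equals $2^{-a}\mathcal D_Th(I)$. Here $\mathcal D_T$ is the corresponding minor of the matrix $(\partial/\partial T_{ab})$, and all its indices exceed $k$.

Apply Lemma 2(c) to $h$. Then, for fixed $T$ and $K$, apply Lemma 3 to $TB_K$, whose norm is at most $4$. This gives
$$
\mathcal D_Th(I)=\int\nu(dT_1)\int(\mathcal D_T^*\mathbf s)(T)\,\Psi(T_1TB_K)\,dT+\mathcal E,\qquad \mathbb E\|\mathcal E\|_\diamond\le\Lambda\delta_j. \tag{A.11}
$$
The same formula holds when $\mathcal D_T$ is the identity operator.

**3°. Using the mask.** Let $\mathcal D_T$ have order at least $r$, and let $J$ consist of $r$ of its column indices. Fix $K_1,\dots,K_j$ and $T_1$. Factor $T_1=T_2O$, where $O$ has $R$ orthonormal rows.

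Split the columns of $T$ into three blocks: the first $k$ columns $T_0$, the columns $T_J$, and the remaining columns $T_*$. Let $B_J$ and $B_*$ be the corresponding rows of $B$. With $G=OT_0$,
$$
OTB_K=\big(G,\ GK+\varepsilon OT_JB_J+\varepsilon OT_*B_*\big). \tag{A.12}
$$

Laplace expansion along $J$ writes $\mathcal D_T^*\mathbf s$ as a sum of at most $2^n$ products $w_0(T_0)w_1(T_J)w_2(T_*)$. Each factor is bounded by $\Lambda$ and supported on matrices of norm at most $2$. The factor $w_1$ is an $r\times r$ minor of derivatives applied to a compactly supported function. Its Fourier transform therefore vanishes on matrices of rank less than $r$.

Fix $T_*$. Rotate $\mathbb R^{n_{j+1}}$ so that the rows of $B_J$ are supported on the first $r$ coordinates, and fix the other columns of $K$. We now have the setting of Lemma 4:

- The image of $w_0\,dT_0$ under $T_0\mapsto G$ has a density bounded by $\Lambda$ and supported on $\|G\|\le2$. We absorb this density and all fixed quantities into $\psi$.
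- Let $\lambda$ be the image of $w_1\,dT_J$ under $T_J\mapsto\varepsilon OT_JB_J$. It has total variation at most $\Lambda$ and is supported on $\|X\|\le20\varepsilon$. Moreover, $\widehat\lambda(\Xi)=\widehat w_1(\varepsilon O^T\Xi B_J^T)$ vanishes when $\operatorname{rank}\Xi<r$.

Apply Lemma 4 to $\psi/\Lambda$ and $\lambda/\Lambda$. The density of $K$ is at most $\Lambda$, so we may integrate over its other columns, and over $T_*$, at the cost of another factor $\Lambda$. The inner integral in (A.11) thus has expected norm at most $\Lambda\varepsilon^{1/2}$. Since $\delta_j\ge\varepsilon^{1/2}$, the induction is complete. ∎

**Proof of Theorem 2.** Pad $B$ and $B'$ with zero rows so that they have the same size. Use (A.11) with $j=m-1$, $\mathcal I=\{1,\dots,N\}$ and $\mathcal D_T$ the identity operator. Its left side is $F^m_{\mathcal I}(B^TB)$.

As in (A.12), the main term is a signed mixture, of total variation at most $\Lambda$, of expressions
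$$
\int_{\|G\|\le2}w(G)\,\Psi\big(T_2(G,\ GK+\varepsilon QB)\big)\,dG,\qquad |w|\le\Lambda,\quad\|Q\|\le2 .
$$
The mixing measure does not depend on $B$ or on the keys.

For $G$ of full row rank, with pseudoinverse $G^+$, we have $GK+\varepsilon QB=G(K+\varepsilon G^+QB)$. This shift changes the law of $K$ by at most $\Lambda\varepsilon\|G^+\|$ in total variation. Also $\int_{\|G\|\le2}\|G^+\|\,dG\le\Lambda$. To see this, bound $\|G^+\|$ by the sum of the reciprocal distances from each row to the span of the others, and use $k\ge R+1$.

After averaging over $K$, we may therefore replace $B$ by $0$ in the main term at cost $\Lambda\varepsilon$. The same holds for $B'$. Hence
$$
\big\|\mathbb EF^m_{\mathcal I}(B^TB)-\mathbb EF^m_{\mathcal I}(B'^TB')\big\|_\diamond\le\Lambda\varepsilon^{1/2}.
$$
Lemma 1 removes the added noise, and $\Lambda\varepsilon^{1/2}\le\varepsilon^{1/4}$. ∎

### A.6 Proof of Theorem 1 and Corollary 1

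**Proof of Theorem 1.** Let $m=\lfloor c(d^2/M)^{1/3}\rfloor$. If $m\le1$, there is nothing to prove. Otherwise put
$$
k=\lfloor(d-1)/m\rfloor,\qquad \ell=\frac{\ln(\kappa/2)}{2m}.
$$
For $c$ small and $C$ large, we have $k\ge1000$ and $\ell\ge n^{C_0}$. Also $kr\ell$ is at least an absolute constant times $d^2\log\kappa/m^3$. The memory condition in (4.1) therefore holds. It suffices to show that $N\le2^{m-1}$ samples are not enough.

Take $B_\pm=(I,\pm\frac12e)\in\mathbb R^{(n_m-1)\times n_m}$, where $e$ is the last basis vector. Unrolling (4.2), an observation has the form
$$
z=g\,\operatorname{diag}(I_k,\varepsilon I_k,\dots,\varepsilon^{m-1}I_k,\varepsilon^mI)\,\big(I+E,\ \pm\tfrac12e_d+b\big),\qquad g\sim\mathcal N(0,I_d).
$$
The matrix $(E,b)$ consists of the keys padded with zeros. Its norm is at most $1/10$, and its last row is zero.

Thus $\eta=\phi^Tx^*$ exactly, with
$$
x^*=(I+E)^{-1}(\pm\tfrac12e_d+b),\qquad \|x^*\|\le\tfrac23,\qquad x^*_d=\pm\tfrac12 .
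$$
The covariance of $\phi$ has spectrum in $[0.81\varepsilon^{2m},1.21]$, and $\varepsilon^{2m}=2/\kappa$. Hence $z/1.1$ follows (1.1).

If an algorithm solves the problem, the sign of $\widehat x_d$ identifies each of the two cases with probability at least $2/3$. This contradicts Theorem 2. ∎

**Proof of Corollary 1.** Keep the same parameters. From each observation $z$, form the pair $(z+2ye_n/\kappa,\ y)$, where $y$ is an independent random sign. Train the learner on $N$ such pairs. Then test it on one more pair and record whether it is correct. This is a streaming algorithm with $N+1$ samples.

Under $B_+$, the pairs satisfy the hypotheses with $w$ proportional to $(-x^*,1)$. The prediction is therefore correct with probability at least $0.51$.

Under $B=I_{n_m}$, the last coordinate of $z$ contains independent Gaussian noise of variance $2/\kappa$. No prediction is then correct with probability above $\frac12+\sqrt{2/\kappa}$.

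Theorem 2 forces $N+1>2^{m-1}$, which gives (3.1). ∎

### A.7 Proof of Theorem 3

**1°. The preconditioner.** Suppose $\Sigma_j\preceq I$, and let $\mu_j=\lambda_{\min}(\Sigma_j)$. Rounding changes $\Sigma_j$ by at most $dh\le\gamma$ in norm. Hence
$$
\Sigma_j+\gamma I\preceq\widetilde\Sigma_j\preceq\Sigma_j+3\gamma I,\qquad \tfrac12I\preceq V_j^T\widetilde\Sigma_jV_j\preceq I .
$$
It follows that $\Sigma_{j+1}=V_j^T\Sigma_jV_j\preceq I$ and
$$
\mu_{j+1}\ge\frac{\mu_j}{2(\mu_j+3\gamma)}\ge\min\{\tfrac14,\ \kappa^{1/m}\mu_j\}.
$$
Thus $\frac14I\preceq P_m^T\Sigma P_m\preceq I$.

The entries of $V_j$ have $O(\log d+\log\kappa/m)$ bits. Those of $P_j$ therefore have $O(\log\kappa)$ bits.

**2°. Access to the entries.** By Cramer's rule, an entry of $V_j$ is determined by three subdeterminants of the integer matrix $\widetilde\Sigma_j/h$. Each of these has $O(d\log\kappa)$ bits.

To compute such a determinant modulo a prime larger than $d$, obtain the traces of the powers of the submatrix by repeated matrix–vector products, and apply Newton's identities. Combine $O(d\log\kappa)$ such primes, one at a time, by the Chinese remainder theorem. This takes $O(d)$ words and $\mathrm{poly}(d,\log\kappa)$ requests for entries of $\widetilde\Sigma_j$.

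To answer a request for entry $(a,b)$ of $\widetilde\Sigma_j$, first compute $P_je_a$ and $P_je_b$ exactly. This uses recursive requests for entries of $V_0,\dots,V_{j-1}$. Then average $(\phi^TP_je_a)(\phi^TP_je_b)$ over fresh samples, and round as in Algorithm 1.

The recursion has depth $m$ and uses $O(d)$ words per level. The whole run makes at most $Q=(d\log\kappa)^{O(m)}$ requests.

**3°. Consistency.** The matrix $\Sigma_j$ does not depend on $u_j$. So with probability at least $1-3md^2/q\ge0.97$, every entry of every matrix $\Sigma_j/h+u_j$ is more than $1/q$ away from the integers.

The averaged variables are products of two centered Gaussians of variance at most one. By Bernstein's inequality, $O((q/h)^2\log(2Q))$ samples per request make all averages accurate to $h/(2q)$, with probability at least $0.97$. Accumulators of $O(\log\kappa)$ bits add at most $h/(2q)$ to the error.

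On these events, every request returns exactly the value defined in Algorithm 1. Since $(q/h)^2=O(m^2d^6\kappa^{2/m})$, the sample count is as claimed.

**4°. Convergence.** Write $P=P_m$ and $e=P^{-1}(x-x^*)$. Step 3 replaces $e$ by $(I-P^T\widehat\Sigma P)e$, where $\widehat\Sigma$ is the empirical second-moment matrix of the mini-batch.

Take mini-batches of size $O(d\log\kappa)$. With probability at least $0.97$, all of them satisfy $\|P^T(\widehat\Sigma-\Sigma)P\|\le1/8$. Each update then contracts $\|e\|$ by a factor $7/8$.

Since $\|P^{-1}\|\le2$ and $\|P\|\le\sqrt\kappa$, it takes $O(\log\kappa)$ updates to reach $\|x-x^*\|\le1/4$. By the same norm bounds, storing $x$ and $\widehat g$ to $O(\log\kappa)$ bits per coordinate adds less than $1/4$ to the final error. ∎
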